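\documentclass[11pt,fleqn]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Sb}{\overline\Sigma}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\Lie}{\operatorname{Lie}}

\begin{document}
\title{Finiteness of families of embedded minimal surfaces\\ with finite total curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
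We prove that the complete embedded minimal surfaces in $\R^3$ with finite total curvature and given genus form finitely many connected families. More precisely, in any codimension, the space of embedded minimal surfaces with given total curvature is a union of open simplices in a finite complex which compactifies it. We also prove that, apart from the plane and the catenoid, none of these surfaces in $\R^3$ has Weierstrass data defined over the algebraic numbers. The finiteness results come from o-minimality of abelian integrals, and the transcendence result from the analytic subgroup theorem.
\end{abstract}

\section{Introduction}

We consider complete minimal immersions $X:\Sigma\to\R^n$, $n\geq 3$, of a connected surface without boundary, whose Gauss curvature $K$ satisfies
\begin{equation}\label{ftc}
\int_\Sigma |K|\,dA=2\pi d<\infty .
\end{equation}
Suppose that $\Sigma$ is orientable. By the theorems of Osserman and Chern--Osserman \cite{CO}, $\Sigma$ is then conformally a compact Riemann surface $\Sb$ of some genus $g$ with $r\geq 1$ points $p_1,\dots,p_r$ removed, the map $X$ is proper, and
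\begin{equation}\label{weierstrass}
X=\Re\int\omega,\qquad \omega=(\omega_1,\dots,\omega_n),\qquad \omega_1^2+\dots+\omega_n^2=0,
\end{equation}
with differentials $\omega_j$ meromorphic on $\Sb$ and holomorphic on $\Sigma$. At the end $p_k$, the vector $\omega$ has a pole of order $m_k\geq2$, and
\begin{equation}\label{degree}
d=2g-2+m_1+\dots+m_r .
\end{equation}
The Weierstrass data $(\Sb,\omega)$ are algebraic objects. To give an embedded surface they must meet two further conditions, which are not algebraic:
\begin{itemize}
\item[(a)] the period condition $\Re\oint_\gamma\omega=0$ for every loop $\gamma$ in $\Sigma$,
\item[(b)] the injectivity of $X$.
\end{itemize}

For $r\geq2$ we write $\M_{g,r}$ for the set of complete embedded minimal surfaces in $\R^3$ with finite total curvature, genus $g$ and $r$ ends. (For $r=1$ there are only planes.) It carries the topology of smooth convergence on compact sets, with multiplicity one. The ends of such a surface are parallel and have $m_k=2$ \cite{JM,HK}. When they are horizontal, they are graphs
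\begin{equation}\label{ends}
x_3=\alpha_k\log\sqrt{x_1^2+x_2^2}+O(1),\qquad \alpha_1\leq\dots\leq\alpha_r .
\end{equation}
We denote by $\M_{g,r}(\alpha)$ the set of surfaces with horizontal ends and logarithmic growths $\alpha=(\alpha_1,\dots,\alpha_r)$.

\medskip

The problem of describing the spaces $\M_{g,r}$, and of organizing their elements into families, is discussed in \cite[Section 5]{HK} and \cite{AIM}. A classification is known in a few cases.
\begin{itemize}
\item[(i)] For $r=2$ \cite{Schoen} and for $g=0$ \cite{LR}, the only surface is the catenoid.
\item[(ii)] Up to similarities, $\M_{1,3}$ is a half-open interval which starts at Costa's surface \cite{Costa,HK}.
\end{itemize}
Many further examples have been obtained by gluing \cite{Kapouleas,Traizet}. Three general results are close to our subject. P\'erez and Ros \cite{PR2} established a real analytic structure for the moduli problem. Ros \cite{Ros} described how a sequence in $\M_{g,r}$ can break up into simpler surfaces, and obtained compactness modulo similarities for $g=1$, $r\geq5$. Meeks, P\'erez and Ros \cite{MPR} proved that for each $g$ only finitely many of the spaces $\M_{g,r}$ are non-empty.

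These results leave open whether $\M_{g,r}$ has finitely many components. The space is in general not compact, even modulo similarities, because catenoidal necks can pinch. A local analytic structure does not prevent infinitely many families from accumulating at such a degeneration. There the periods stop being analytic, since they involve the logarithms of the neck sizes. Condition (b) is a second difficulty: a connected family of immersions could conceivably enter and leave the embedded locus infinitely often. We show that neither phenomenon occurs.

\subsection{Statement of results}

\begin{theorem}\label{thm: finite}
For every $g\geq0$ there is a number $N(g)$ with the following properties.
\begin{itemize}
\item[{\rm (a)}] The spaces $\M_{g,r}$, $r\geq2$, have together at most $N(g)$ path components.
\item[{\rm (b)}] For every $r\geq 2$ and every $\alpha\in\R^r$, the space $\M_{g,r}(\alpha)$ has at most $N(g)$ path components.
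\end{itemize}
\end{theorem}

\begin{remark}
No symmetry or non-degeneracy is assumed. A complete embedded minimal surface of finite topology in $\R^3$ is proper \cite{CM}, and has finite total curvature if it has at least two ends \cite{Collin}. Part (a) therefore covers all complete embedded minimal surfaces of genus $g$ with a finite number $r\geq2$ of ends. Surfaces with a single helicoidal end are not covered. The proof gives no explicit value for $N(g)$, and it does not decide which $\M_{g,r}$ are empty.
\end{remark}

The second result describes the whole topology of these spaces, in any codimension. Let $\I_{n,d}$ be the set of images of complete minimal immersions in $\R^n$ with total curvature at most $2\pi d$. For an integer $d\geq1$, let $\E_{n,d}$ be the space of complete embedded minimal surfaces with total curvature exactly $2\pi d$, again with the topology of smooth convergence. In both definitions the surfaces are connected but need not be orientable. By (\ref{degree}),
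\begin{equation}\label{MinE}
\M_{g,r}\subset\E_{3,\,2(g+r-1)} .
\end{equation}
For a closed set $F\subset\R^n$ we put $\widehat F=F\cup\{\infty\}$, viewed in the sphere $\mathbb S^n$ by stereographic projection. The Hausdorff distance $\rho(F,F')$ between $\widehat F$ and $\widehat F'$ turns the closed subsets of $\R^n$ into a compact metric space $\mathcal K$.

\begin{theorem}\label{thm: tame}
Let $n\geq3$ and $d\geq1$.
\begin{itemize}
\item[{\rm (a)}] Let $\M$ be one of the spaces $\E_{n,d}$ or $\M_{g,r}$. The inclusion $\M\subset\mathcal K$ is a topological embedding. The closure of $\M$ in $\mathcal K$ is homeomorphic to a finite simplicial complex, in such a way that $\M$ corresponds to a union of open simplices.
\item[{\rm (b)}] The members of $\I_{n,d}$ fall into finitely many classes under topological ambient isotopy of $\R^n$.
\item[{\rm (c)}] For $S,S'\in\I_{n,d}$, the sum of the Betti numbers of $S\cap S'$ is bounded by a constant which depends only on $n$ and $d$.
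\end{itemize}
\end{theorem}

\begin{remark}
By (a), $\M$ is locally contractible and has the homotopy type of a finite complex. Moreover, every limit in $\mathcal K$ of a sequence in $\M$ is also the limit of a continuous one-parameter family in $\M$.
\end{remark}

\begin{remark}
For embedded surfaces in $\R^3$, part (b) follows from the unknottedness theorem of Meeks and Yau \cite{MY}. Its interest lies in immersed surfaces and in surfaces in $\R^4$, which can be knotted. Part (c) is a theorem of B\'ezout type: it bounds, for instance, the number of isolated intersection points of two minimal surfaces in $\R^4$ in terms of their total curvatures. For two-sided surfaces in $\R^3$ the Morse index bounds the total curvature \cite{ChM}, so that (b) and (c) also hold under an index bound.
\end{remark}

Statements of this kind would be classical if the spaces were cut out by polynomial equations and inequalities in the Weierstrass data. Our third result rules out any such description with algebraic coefficients. Recall that a non-planar surface of finite total curvature has finitely many points where $K=0$.

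\begin{theorem}\label{thm: transcendental}
Let $S\in\M_{g,r}$ be different from a catenoid. Let $\nu_0$ be the limiting unit normal at one of its ends, and let $\nu_1,\dots,\nu_m$ be the unit normals at the points of $S$ where $K=0$. Then at least one of the numbers
\[
\langle\nu_i,\nu_j\rangle,\qquad 0\leq i<j\leq m,
\]
is transcendental. In particular, no surface similar to $S$ has Weierstrass data $(\Sb,\omega)$ defined over the field $\Qb$ of algebraic numbers.
\end{theorem}

\begin{remark}
A non-empty semialgebraic set defined over $\Qb\cap\R$ has a point with algebraic coordinates. Hence, for $r\geq3$, the set of Gram matrices $(\langle\nu_i,\nu_j\rangle)$ of surfaces in $\M_{g,r}$ contains no such set.
\end{remark}

\begin{example}
Costa's surface lives on the square torus $\C/(\Z+i\Z)$, which is defined over $\Qb$. Its stereographic Gauss map is $G=2\sqrt{2\pi}\,e_1/\wp'$, with $e_1=\wp(1/2)=\Gamma(1/4)^4/(8\pi)$. The four points with $K=0$ are given by $\wp^2=e_1^2/3$. At these points
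\[
|\langle\nu_0,\nu_j\rangle|=\frac{t-1}{t+1},\qquad t=|G|^2=\frac{24\sqrt3\,\pi^2}{\Gamma(1/4)^4}.
\]
Thus the conformal type alone can be algebraic.
\end{example}

\subsection{Outline of the paper}

Section \ref{sec: definable} lists what we need about o-minimal geometry. In Section \ref{sec: family} we cut a surface into a bounded number of patches, each given by abelian integrals along segments. We then let the patches move independently of each other. This produces a definable family which contains all our surfaces along with many other sets, and conditions (a) and (b) are imposed afterwards, on the sets themselves. In this way no degeneration has to be analyzed. The use of tameness of abelian integrals to obtain uniform finiteness goes back to Varchenko and Khovanskii \cite{Var,Kho}, and is now common in Hodge theory \cite{BKT}.

Section \ref{sec: periods} treats algebraic differentials with imaginary periods by means of W\"ustholz's theorem. Braden \cite{Braden} used that theorem in a similar spirit for spectral curves of monopoles. Related results for differentials of the third kind are in \cite{Scholl,BK}, and the device of pairing a variety with its complex conjugate is used in \cite{BK}. The three theorems are proved in Section \ref{sec: proofs}.

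\section{Definable families}\label{sec: definable}

A set or a map is called \emph{definable} if it is definable, with real parameters, in the structure $\R_{\rm an,exp}$. This structure is o-minimal \cite{DM,DMM}. Semialgebraic sets, globally subanalytic sets and the function $\log$ are definable. So is every set described in terms of definable sets by a first-order formula, that is, by Boolean operations and quantifiers over real numbers. This includes closures, limits and derivatives. A \emph{definable family} $(F_a)_{a\in A}$ of subsets of a definable set $Y$ consists of the fibres of a definable set $F\subset A\times Y$.

We use the following results. The first three can be found in \cite[Chapters 9, 8 and 6]{vdD}.

\begin{itemize}
\item[(D1)] \emph{Triviality.} Let $(F_a)_{a\in A}$ be a definable family of subsets of $Y$. There is a partition of $A$ into finitely many path connected definable sets $A_i$, with points $a_i\in A_i$ and definable homeomorphisms
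\[
A_i\times Y\to A_i\times Y,\qquad (a,y)\mapsto(a,h_{i,a}(y)),
\]
such that $h_{i,a}(F_{a_i})=F_a$ for all $a\in A_i$. The same holds with `semialgebraic' in place of `definable'.
\item[(D2)] \emph{Triangulation.} If $Y'\subset Y$ are definable, there is a homeomorphism of $Y$ onto a union of open simplices of a finite complex, which maps $Y'$ onto such a union as well.
\item[(D3)] \emph{Choice.} A definable equivalence relation has a definable set of representatives.
\item[(D4)] \emph{Integration} (\cite{CLR}, see also \cite{ClM}). Let $T$ be a semialgebraic set and $\varphi:T\times[0,1]\to\R$ a semialgebraic function, integrable in the last variable for each $\tau\in T$. Then $\tau\mapsto\int_0^1\varphi(\tau,t)\,dt$ is a polynomial in globally subanalytic functions and logarithms of positive globally subanalytic functions. In particular it is definable.
\item[(D5)] \emph{Hausdorff limits} (\cite{MS,LS}). The Hausdorff limits of sequences from a definable family of non-empty compact subsets of $\mathbb S^n$ form a definable family.
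\item[(D6)] \emph{Metric spaces} (\cite{Walsberg}). Let $B$ be a definable set with a definable metric for which it is separable. Then this metric space is definably homeomorphic to a definable subset of some $\R^q$ with the Euclidean topology.
\end{itemize}

Two consequences of (D1) and (D2) will be used repeatedly. First, the parameters $a$ for which $F_a$ has a given topological property form a definable set, namely a union of some of the $A_i$. Secondly, the Betti numbers of $F_a$ and its number of path components are bounded independently of $a$.

The set $T$ in (D4) is not required to be compact, and this is what gives control up to the degenerate surfaces. The results (D5) and (D6) are needed only for Theorem \ref{thm: tame}(a).

\section{Construction of a definable family of minimal surfaces}\label{sec: family}

\subsection{Model patches}

Fix an integer $D\geq2$. Let $A_D$ be the set of tuples $a=(P_1,\dots,P_n,U,z_0,w_0,c)$ which satisfy the following conditions.
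\begin{itemize}
\item[(a)] Each $P_j\in\C[z,w]$ has degree at most $D$ in each variable, and $\deg_wP_j\geq1$.
\item[(b)] $U=\{z\in\C: s_1<\Re z<s_2\}$ with $-\infty\leq s_1<s_2\leq+\infty$.
\item[(c)] For every $z\in U$ and every $j$, the polynomial $P_j(z,\cdot)$ has exactly $\deg_wP_j$ distinct roots.
\item[(d)] $c\in\R^n$, and $(z_0,w_0)$ is a point of
\[
Z_a=\{(z,w)\in U\times\C^n:\ P_j(z,w_j)=0\mbox{ for }j=1,\dots,n\}.
\]
\end{itemize}
We identify $[-\infty,+\infty]$ with $[-1,1]$ by $s\mapsto s/(1+|s|)$, so that $A_D$ becomes a semialgebraic set.

By (c), the projection $Z_a\to U$ is a finite unramified covering. As $U$ is convex, the component of $Z_a$ through $(z_0,w_0)$ is the graph of a holomorphic map $f_a:U\to\C^n$. We define
\begin{equation}\label{patch}
X_a(z)=c+\Re\int_0^1(z-z_0)\,f_a\bigl(z_0+t(z-z_0)\bigr)\,dt,\qquad z\in U,
\end{equation}
and we call $\Pi_a=X_a(U)\subset\R^n$ a \emph{patch of degree $D$}.

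\begin{lemma}\label{lemma: patches}
The patches of degree $D$ form a definable family.
\end{lemma}

\begin{proof}
Apply the semialgebraic version of (D1) to the family $(Z_a)$. Each model fibre has finitely many connected components, and these are semialgebraic. Hence the condition that $(z,w)$ and $(z_0,w_0)$ lie in the same component of $Z_a$ is semialgebraic in $(a,z,w)$. This says that $(a,z)\mapsto f_a(z)$ is semialgebraic. The integrand in (\ref{patch}) is therefore semialgebraic in $(a,z,t)$, and it is continuous in $t\in[0,1]$. By (D4) the map $(a,z)\mapsto X_a(z)$ is definable, and so is the family of its images.
\end{proof}

\subsection{Decomposition of a surface into patches}

\begin{proposition}\label{prop: family}
For all $n$ and $d$ there is a definable family $(F_b)_{b\in B}$ of closed subsets of $\R^n$ which contains every member of $\I_{n,d}$.
\end{proposition}

\begin{proof}
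A non-orientable immersion has the same image as its orientable double cover. At the cost of doubling $d$, we may thus restrict attention to orientable immersions $X:\Sigma\to\R^n$. By (\ref{degree}), total curvature at most $2\pi d$ implies that
\[
2g-2+\sum_km_k\leq d,\qquad g\leq d/2,\qquad r\leq d/2+1 .
\]
Put $D=2d+2$.

By the Riemann--Roch theorem there is a non-constant meromorphic function $z$ on $\Sb$ of degree at most $g+1$. The differential $dz$ has at most $2g-2+2(g+1)=4g$ zeros, and the map $z$ has at most $4g$ critical points. The function $f_j=\omega_j/dz$ consequently has at most
\[
\sum_km_k+4g\leq d+2g+2\leq D
\]
poles, counted with multiplicity. It follows that $P_j(z,f_j)=0$ for an irreducible polynomial $P_j$ of degree at most $D$ in each variable, with $\deg_wP_j\geq1$.

Let $Q\subset\C$ consist of the finite critical values of $z$, the finite values $z(p_k)$, and the zeros of the leading coefficients and of the discriminants of the $P_j$ with respect to $w$. None of these discriminants vanishes identically, because $P_j$ is irreducible. Hence
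\[
\#Q\leq 2D+n(D+2D^2)\leq 4nD^2 .
\]
The vertical lines through the points of $Q$ divide $\C$ into at most $4nD^2+1$ open sets $U$ of the form (b), and (c) holds on each of them. Over each $U$, the map $z$ has $\deg z\leq D$ holomorphic inverse branches $\psi:U\to\Sigma$. For such a branch, the graph of $(f_1,\dots,f_n)\circ\psi$ is a component of the covering in (d). Choose $z_0\in U$ and put
\[
w_0=(f_1,\dots,f_n)(\psi(z_0)),\qquad c=X(\psi(z_0)).
\]
Then (\ref{weierstrass}) shows that $X\circ\psi=X_a$ for the resulting $a\in A_D$.

The sets $\psi(U)$ together are dense in $\Sigma$, and $X(\Sigma)$ is closed because $X$ is proper. With $L=(4nD^2+1)D$, and repeating patches if necessary, we obtain
\begin{equation}\label{union}
X(\Sigma)=\overline{\Pi_{a_1}\cup\dots\cup\Pi_{a_L}}\qquad\mbox{for some }a_1,\dots,a_L\in A_D .
\end{equation}
Let $B=A_D^L$, and for $b=(a_1,\dots,a_L)\in B$ let $F_b$ be the right hand side of (\ref{union}). This family is definable by Lemma \ref{lemma: patches}.
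\end{proof}

\subsection{Selection of the embedded surfaces}

For most $b$ the patches do not fit together. We now show that the parameters for which they form an embedded minimal surface, with prescribed total curvature, are singled out by a first-order condition.

For a minimal surface $S\subset\R^n$ and $e\in\mathbb S^{n-1}$, let $\kappa_S(e)\in\{0,1,\dots,\infty\}$ be the number of critical points of the height function $\langle x,e\rangle$ on $S$. We have the Chern--Lashof formula \cite{CL}
\begin{equation}\label{chernlashof}
\frac1{|\mathbb S^{n-1}|}\int_{\mathbb S^{n-1}}\kappa_S(e)\,de=\frac1{2\pi}\int_S|K|\,dA ,
\end{equation}
where both sides may be infinite. Indeed, the map from the unit normal bundle to $\mathbb S^{n-1}$ has Jacobian $|\det A_\nu|$, where $A_\nu$ is the shape operator. By minimality $\det A_\nu\leq0$ for every $\nu$. By the Gauss equation, the integral of $|\det A_\nu|$ over a fibre is then $|K|\,|\mathbb S^{n-3}|/(n-2)=|K|\,|\mathbb S^{n-1}|/(2\pi)$, and (\ref{chernlashof}) follows from the area formula.

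\begin{proposition}\label{prop: embedded}
Let $\M$ be one of the spaces $\E_{n,d}$ or $\M_{g,r}$. There is a definable family $(S_a)_{a\in A}$ whose members are exactly the elements of $\M$.
\end{proposition}

\begin{proof}
Take the family $(F_b)$ of Proposition \ref{prop: family}, and consider the following conditions on $b$.
\begin{itemize}
\item[(i)] Every point of $F_b$ has a neighborhood which, in suitable orthonormal coordinates, is the product of a disk in $\R^2$ and a ball in $\R^{n-2}$, and in which $F_b$ is the graph of a $C^2$ solution of the minimal surface system.
\item[(ii)] $F_b$ is non-empty and connected.
\item[(iii)] The set of $e$ with $\kappa_{F_b}(e)=d$ is dense in $\mathbb S^{n-1}$.
\end{itemize}
Condition (i) is first-order. It quantifies over a point, an orthogonal matrix and two radii; the graphing function is determined by $F_b$, and so are its derivatives. Condition (ii) is definable by (D1). Condition (iii) is first-order since $d$ is a fixed integer. We claim that (i)--(iii) hold if and only if $F_b\in\E_{n,d}$.

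By (i) and (ii), $F_b$ is a connected embedded minimal surface, and it is complete because it is closed. A dense definable subset of $\mathbb S^{n-1}$ has a complement of smaller dimension, hence of measure zero. So (iii) and (\ref{chernlashof}) show that the total curvature is $2\pi d$.

Conversely, a surface $S\in\E_{n,d}$ satisfies (i) and (ii). If $S$ is orientable, the critical points of $\langle x,e\rangle$ are the zeros in $\Sigma$ of the differential $\langle\omega,e\rangle$. For almost all $e$ this differential is not identically zero, and then it has at most $2g-2+\sum m_k=d$ zeros. If $S$ is not orientable, this argument gives at most $2d$ zeros on the double cover, and again $\kappa_S(e)\leq d$. By (\ref{chernlashof}) the mean of $\kappa_S$ is $d$. Thus $\kappa_S=d$ almost everywhere, which gives (iii).

This proves the proposition for $\E_{n,d}$. By (\ref{MinE}), $\M_{g,r}$ is obtained by prescribing in addition the homeomorphism type of $F_b$. That is a definable condition by (D1).
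\end{proof}

\subsection{Comparison of the two topologies}

Smooth convergence $S_k\to S$ means that every point of $\R^n$ has a neighborhood in which, for large $k$, either $S$ and $S_k$ are empty, or they are graphs of functions $u$ and $u_k$ over one disk, with $u_k\to u$ in $C^\infty$. It implies that $\rho(S_k,S)\to0$. The converse holds when the total curvature is fixed, by a standard concentration argument (compare \cite{CS,Ros}).

\begin{proposition}\label{prop: topology}
Let $d\geq1$ and $S_k,S\in\E_{n,d}$. If $\rho(S_k,S)\to0$, then $S_k\to S$ smoothly.
\end{proposition}

\begin{proof}
We use the curvature estimate of Choi and Schoen \cite{CS}: there is $\epsilon=\epsilon(n)>0$ such that a properly embedded minimal surface with total curvature less than $\epsilon$ in a ball $B(x,2t)$ satisfies $|A|\leq1/t$ in $B(x,t)$. Here $|A|^2=2|K|$. The usual proof works in every codimension. Namely, suppose that $(2t-|y-x|)|A(y)|$ has a maximum larger than $1$ at $y$, and rescale so that $|A(y)|=1$. Then $|A|\leq2$ in $B(y,1/2)$. Interior estimates for minimal graphs give $|A|\geq1/2$ on a disk of fixed size, which carries a definite amount of total curvature.

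It is enough to show that every subsequence of $(S_k)$ has a smoothly convergent subsequence. Let $\mu_k$ and $\mu_S$ be the measures $|K|\,dA$ of $S_k$ and $S$, viewed as measures on $\R^n$. We may assume that $\mu_k$ converges vaguely to a measure $\mu$, whose mass is at most $2\pi d$. Let $Z$ be the finite set of atoms of $\mu$ with mass at least $\epsilon$.

A point outside $S$ has a neighborhood which misses $S_k$ for large $k$. Let $x\in S\setminus Z$. Near $x$ the surfaces $S_k$ have uniformly bounded curvature, so each of their points lies on a graph of fixed size, with uniform bounds on all derivatives. Every limit of such graphs is contained in $S$. Consequently there is a small cylinder around $x$, over a disk in $T_xS$, in which $S$ is a single graph and $S_k$ is a union of $q_k\geq1$ disjoint graphs, all converging smoothly to that of $S$. Inside this cylinder,
\begin{equation}\label{sheets}
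\mu\geq\bigl(\limsup_{k\to\infty} q_k\bigr)\,\mu_S .
\end{equation}
In particular $\mu\geq\mu_S$. Since $\mu_S$ has mass $2\pi d$, we get $\mu=\mu_S$, and so $Z$ is empty. The surface $S$ is connected, real analytic and not flat, so $\mu_S$ gives positive mass to each of the cylinders. Now (\ref{sheets}) forces $q_k=1$ for large $k$.
\end{proof}

\section{Algebraic differentials with imaginary periods}\label{sec: periods}

We regard $\Qb$ as a subfield of $\C$. The analytic subgroup theorem of W\"ustholz \cite{Wu} will be used in the following form, see \cite[Chapter 6]{HW}.

\begin{itemize}
\item[(W)] Let $\mathcal G$ be a connected commutative algebraic group over $\Qb$, and let $u\in\Lie\mathcal G_\C$ be such that $\exp u\in\mathcal G(\Qb)$. Then the smallest $\Qb$-subspace of $\Lie\mathcal G$ whose complexification contains $u$ is the Lie algebra of a connected algebraic subgroup of $\mathcal G$.
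\end{itemize}

We also need the universal vector extension $J^\natural$ of the Jacobian $J$ of a smooth projective curve $C$ over $\Qb$, see e.g.\ \cite{Bost,HW}. It is a commutative algebraic group over $\Qb$, and an extension of $J$ by a vector group. Its Lie algebra is dual to $H^1_{\rm dR}(C/\Qb)$, the space of rational differentials without residues modulo exact ones. Integration identifies $\Lie J^\natural_\C$ with $H_1(C,\C)$, and the kernel of the exponential map with $H_1(C,\Z)$.

\begin{proposition}\label{prop: exact}
Let $\eta$ be a meromorphic differential without residues on a smooth projective curve $C$, both defined over $\Qb$. If all periods of $\eta$ are purely imaginary, then they are all zero.
\end{proposition}

\begin{proof}
Let $C'$ and $\eta'$ be obtained from $C$ and $\eta$ by complex conjugation of the coefficients. Conjugation of the coordinates is an antiholomorphic bijection $\sigma:C(\C)\to C'(\C)$, and
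\begin{equation}\label{conjugate}
\int_{\sigma\delta}\eta'=\overline{\int_\delta\eta}\qquad\mbox{for all }\delta\in H_1(C,\R).
\end{equation}
Let $J'$ be the Jacobian of $C'$, let $\mathcal G=J^\natural\times J'^\natural$, and let $\pi:\mathcal G\to J\times J'$ be the projection. Inside $\Lie\mathcal G_\C$ we have the period lattice and its real span,
\[
\Lambda=H_1(C,\Z)\oplus H_1(C',\Z),\qquad \Lambda_\R=\Lambda\otimes\R .
\]
The differential of $\pi$ maps $\Lambda_\R$ bijectively onto $\Lie(J\times J')_\C$. This gives $\Lambda_\R$ a complex structure $I$, which preserves the two summands. (It is not the scalar multiplication by $i$ in $\Lie\mathcal G_\C$.) Since $\sigma$ is antiholomorphic, $I\sigma=-\sigma I$.

The pair $(\eta,\eta')$ defines a linear form $\ell$ on $\Lie\mathcal G$ over $\Qb$, namely
\[
\ell(\delta,\delta')=\int_\delta\eta+\int_{\delta'}\eta' .
\]
Fix $\gamma\in H_1(C,\Z)$ and put $u=(\gamma,\sigma\gamma)\in\Lambda$. Then $\exp u$ is the identity of $\mathcal G$, and $\ell(u)=2\Re\int_\gamma\eta=0$. By (W) there is a connected algebraic subgroup $\mathcal H\subset\mathcal G$ with
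\[
u\in\Lie\mathcal H_\C\subset\ker\ell .
\]

The image $\mathcal B=\pi(\mathcal H)$ is an abelian subvariety of $J\times J'$. The kernel of $\mathcal H\to\mathcal B$ is an algebraic subgroup of a vector group, hence itself a vector group. So $\mathcal H(\C)\to\mathcal B(\C)$ induces an isomorphism of fundamental groups. In other words,
\[
\Lambda\cap\Lie\mathcal H_\C=H_1(\mathcal B,\Z)
\]
as subgroups of $\Lambda$. The real span of this subgroup contains $u$ and lies in $\ker\ell$. It is invariant under $I$, because $\mathcal B$ is a complex subtorus. Therefore $\ell(Iu)=0$. Now $Iu=(I\gamma,-\sigma I\gamma)$, and (\ref{conjugate}) gives
\[
0=\ell(Iu)=2i\,\Im\int_{I\gamma}\eta .
\]
By hypothesis and linearity, $\Re\int_\delta\eta=0$ for every $\delta\in H_1(C,\R)$. Hence $\int_{I\gamma}\eta=0$. The classes $I\gamma$ with $\gamma\in H_1(C,\Z)$ span $H_1(C,\R)$, so all periods of $\eta$ vanish.
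\end{proof}

\section{Finiteness and transcendence}\label{sec: proofs}

\subsection{Proof of Theorem \ref{thm: finite}}

By \cite{MPR}, the number of ends of a properly embedded minimal surface of finite topology in $\R^3$ is bounded in terms of its genus. It is therefore enough to find bounds for fixed $g$ and $r$.

Let $(S_a)_{a\in A}$ be the family of Proposition \ref{prop: embedded} for $\M_{g,r}$. Apply (D1) to the compact sets $\widehat S_a\subset\mathbb S^3$. On each piece $A_i$ we have
\[
\widehat S_a=h_{i,a}(\widehat S_{a_i}),
\]
with $h_{i,a}(y)$ jointly continuous in $(a,y)$. Since $\mathbb S^3$ is compact, $h_{i,a}$ depends continuously on $a$ in the uniform norm. So $a\mapsto S_a$ is continuous on $A_i$ for the metric $\rho$. By Proposition \ref{prop: topology} it is also continuous for smooth convergence. Thus $\M_{g,r}$ is a finite union of continuous images of path connected sets, which proves (a).

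For (b), we note that $S_a$ has horizontal ends if and only if its normal lines tend to the vertical at infinity. This is a first-order condition on $a$. When it holds, for all large $t$ the vertical line through $(t,0,0)$ meets $S_a$ in exactly $r$ points, at heights $y_1(a,t)<\dots<y_r(a,t)$. By (\ref{ends}),
\[
\alpha_k=\lim_{t\to+\infty}\frac{y_k(a,t)}{\log t}.
\]
The logarithmic growths are therefore definable functions of $a$, and the sets
\[
A_i(\alpha)=\{a\in A_i:\ S_a\in\M_{g,r}(\alpha)\},\qquad\alpha\in\R^r,
\]
form a definable family. Their numbers of path components are bounded independently of $\alpha$. Since $\M_{g,r}(\alpha)$ is the union over $i$ of their continuous images, (b) follows. \qed

\subsection{Proof of Theorem \ref{thm: tame}}

The inclusion $\M\subset\mathcal K$ is an embedding by Proposition \ref{prop: topology}. Let $(S_a)_{a\in A}$ be as in Proposition \ref{prop: embedded}. By (D5), the elements of the closure of $\M$ in $\mathcal K$ form a definable family $(T_b)_{b\in B}$. By (D3) we may assume that different parameters give different sets. The function $(b,b')\mapsto\rho(T_b,T_{b'})$ is then a definable metric on $B$. With this metric $B$ is isometric to the closure of $\M$, so it is compact and in particular separable.

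By (D6), this metric space is definably homeomorphic to a definable set $Y\subset\R^q$, which must be compact. The subset
\[
\{b\in B:\ T_b=S_a\mbox{ for some }a\in A\}
\]
is definable, and corresponds to a definable set $Y'\subset Y$. We apply (D2) to the pair $Y'\subset Y$. A compact union of open simplices is a subcomplex, and (a) follows.

For (b), apply (D1) with $Y=\R^n$ to the family $(F_b)$ of Proposition \ref{prop: family}. Two parameters in the same piece are joined by a path $b(t)$, $0\leq t\leq1$, within that piece. Then
\[
h_{i,b(t)}\circ h_{i,b(0)}^{-1},\qquad 0\leq t\leq 1,
\]
is an ambient isotopy which carries $F_{b(0)}$ to $F_{b(1)}$. Finally, the sets $F_b\cap F_{b'}$ form a definable family with parameter $(b,b')$. Their Betti numbers are thus uniformly bounded, which is (c). \qed

\subsection{Proof of Theorem \ref{thm: transcendental}}

Let $S\in\M_{g,r}$, and suppose that all the numbers $\langle\nu_i,\nu_j\rangle$ are algebraic. We show that $S$ is a catenoid.

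\subsubsection*{The Gauss map is algebraic}

Rotate $S$ so that $\nu_0=(0,0,1)$. The third coordinate of each $\nu_j$ is then algebraic. If some $\nu_i$ is not vertical, rotate around the vertical axis until it lies in the $(x_1,x_3)$-plane. Its first coordinate is then algebraic and non-zero, and the products $\langle\nu_i,\nu_j\rangle$ show that all first coordinates are algebraic. Since $|\nu_j|=1$, the second coordinates are algebraic too.

Let $G:\Sb\to\mathbb P^1$ be the stereographic projection of the Gauss map. With $dh=\omega_3$ we have
\begin{equation}\label{gdh}
\omega_1=\tfrac12(G^{-1}-G)\,dh,\qquad \omega_2=\tfrac i2(G^{-1}+G)\,dh .
\end{equation}
At the ends $G$ takes the values $0$ and $\infty$, and its critical points in $\Sigma$ are the points where $K=0$. So all critical values of $G$ lie in $\mathbb P^1(\Qb)$. A finite covering of $\mathbb P^1$ branched only over algebraic points is defined over $\Qb$ (see e.g.\ \cite{Koeck}). We may thus assume that $\Sb$ and $G$ are defined over $\Qb$.

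\subsubsection*{The height differential is algebraic}

The induced metric $\frac12(|G|+|G|^{-1})|dh|$ is regular on $\Sigma$. Hence all zeros and poles of $dh$ lie in $G^{-1}(\{0,\infty\})$. The divisor of the function $dh/dG$ is therefore supported on algebraic points. A divisor defined over $\Qb$ which is principal over $\C$ is principal over $\Qb$. It follows that $dh=c\,\eta$, with $c\in\C^*$ and $\eta$ defined over $\Qb$.

At an end, $\omega$ has a double pole and $G$ is $0$ or $\infty$. By (\ref{gdh}), $dh$ then has at most a simple pole there. It does have a pole at some end, since otherwise $x_3$ would be harmonic on $\Sb$, hence constant. By the period condition, all residues of the $\omega_j$ are real. After a dilation of $S$ we may thus assume that $dh$ has a residue equal to $\pm1$. Then $c\in\Qb$, and by (\ref{gdh}) all three $\omega_j$ are defined over $\Qb$.

\subsubsection*{The flux is vertical}

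At an end where $G=0$, the differential $\omega_1+i\omega_2=-G\,dh$ is holomorphic. At an end where $G=\infty$, the same is true of $\omega_1-i\omega_2=G^{-1}dh$. The residues of $\omega_1$ and $\omega_2$ are real, so in both cases they vanish. The periods of $\omega_1$ and $\omega_2$ are purely imaginary by the period condition, and Proposition \ref{prop: exact} shows that they are zero.

Consequently the flux $\Im\oint_\gamma\omega$ is vertical for every loop $\gamma$ in $S$. By the theorem of L\'opez, P\'erez and Ros \cite{LR,PR1}, a complete embedded minimal surface in $\R^3$ with finite total curvature, horizontal ends and vertical flux is a plane or a catenoid. As $r\geq2$, $S$ is a catenoid.

\medskip

For the last assertion of the theorem, suppose that a surface similar to $S$ has data $(\Sb,\omega)$ defined over $\Qb$. Then $G=\omega_3/(\omega_1-i\omega_2)$, its critical points and the ends are all defined over $\Qb$. So every $\nu_j$ has algebraic coordinates. The products $\langle\nu_i,\nu_j\rangle$ are invariant under similarities, and by what we have just proved $S$ is a catenoid. \qed

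\end{document}
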